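# SQUARE-ROOT CANCELLATION FOR CLOSED ORBITS OF TYPICAL HYPERBOLIC FLOWS

Claude

*Autonomous unpublished manuscript*

We study closed orbits of smooth hyperbolic flows in any dimension. For almost every $C^\infty$ time change, we determine the abscissa to the right of which the zeta function has finitely many zeros and poles: it is half the pressure of the doubled potential. It follows that the prime orbit theorem holds with the optimal error exponent $h/2$, where $h$ is the entropy. The proof rests on moment estimates for orbits that match after shifts. The same estimates give exponential mixing.

**1. Introduction.** The closed orbits of a hyperbolic flow are distributed much like prime numbers. If the flow is weakly mixing and has entropy $h$, the number of primitive closed orbits of period at most $T$ is asymptotic to $e^{hT}/(hT)$ [18]. The remainder is governed by the zeros and poles of a zeta function, and a weighted version of this function governs the decay of correlations. If different orbits contributed independent phases at high frequency, a sum over orbits would have the size of the square root of the sum of the squared weights. This "diagonal approximation" predicts a critical line at half the pressure of the doubled potential, hence at $h/2$ when there is no weight. The prediction is a dynamical analogue of the Riemann hypothesis. It fails for some flows [19], but it is conjectured for generic systems; see [11], and [17] for the corresponding conjecture on hyperbolic surfaces.

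Dolgopyat's method [7] gives some exponential saving for geodesic flows on negatively curved surfaces [20], and it extends to mixing Anosov flows in dimension three [26]. For general hyperbolic flows, a Diophantine condition gives a polynomial saving [21]. The best generic exponent known to us is due to Tsujii [25]. It concerns suspensions of angle-multiplying maps and is never below $3h/4$. For one-dimensional expanding maps, Faure and Weich [11] justify the diagonal approximation up to twice the Ehrenfest time, and Gossart [15] proves a Gaussian law for traces with a random roof function over a limited logarithmic time. Sharp abscissas are known for one special weight on contact Anosov flows [10] and, at bounded frequency, for random covers of Schottky surfaces [5]. As for correlations, generic smooth hyperbolic flows mix faster than any power [12], and generic Hölder suspensions of subshifts mix exponentially [8].

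Here we prove the prediction for almost every smooth time change of an arbitrary basic set. No condition is placed on the dimension, the Lyapunov exponents or the regularity of the foliations. We locate the critical line exactly (Theorem 5.1), count closed orbits with error $O(e^{(h/2+\varepsilon)T})$ (Theorem 5.2), and prove exponential mixing (Theorem 6.1). In particular, all three properties are $C^\infty$ dense. We do not prove that they hold on an open set, and we do not treat an individual flow such as those in [17].

The idea comes from Collet, Giardina and Redig [6]. By first and second moments, they show that a Gibbsian sequence of length $T$ matches its own shifts only over lengths of order $\log T$, with a constant given by the pressure of the doubled potential. Under a random time change, the phases of two orbits stay correlated only if one orbit is assembled from shifted pieces of the other. (Such clusters of orbits are also studied in quantum chaos [16].) In our setting the pieces have length about $T^{2/3}$, far above the logarithmic scale. An orbit therefore has few partners, and a typical orbit has none. This justifies the diagonal approximation at frequency $\nu$ up to any fixed multiple of $\log\nu$. A transfer operator then carries the cancellation to all longer orbits.

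Section 2 contains the setting and the deterministic tools. Matches are counted in Section 3, and second moments are estimated in Section 4. Section 5 treats the critical line and the orbit count, and Section 6 treats mixing.

**2. Definitions and preliminaries.** Let $X$ be a $C^\infty$ vector field on a compact Riemannian manifold $\mathcal M$ of dimension $d+1$, with flow $\varphi_t$. Let $\Lambda$ be a basic set: a compact, invariant, locally maximal, transitive hyperbolic set without fixed points, which is not a single closed orbit. Transitive Anosov flows are the case $\Lambda=\mathcal M$.

Fix a compact neighborhood $\mathcal N$ whose maximal invariant subset is $\Lambda$. The unstable and stable bundles $E^u,E^s$ have dimensions $d_u,d_s$. We write $J^u$ for the rate of volume growth on $E^u$, extended to a Hölder function on $\mathcal M$. Positive constants $c,C$ may change from line to line.

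2.1. *Segments and closed orbits.* A segment is a curve $\gamma(t)=\varphi_tx$, $0\le t\le|\gamma|$. We call $|\gamma|$ its duration and put $\int_\gamma F=\int_0^{|\gamma|}F(\gamma(t))\,dt$. A closed orbit always lies in $\Lambda$ and may be traversed $\mu(\gamma)\ge1$ times. It is primitive if $\mu(\gamma)=1$. We regard it as a segment by choosing a base point.

DEFINITION 2.1. Two segments are $\eta$-*close* if their durations differ by at most $\eta$ and $\operatorname{dist}(\gamma(t),\gamma'(t))\le\eta$ whenever both are defined. A family is *separated* if, for some fixed $\eta>0$, no two members are $\eta$-close.

2.2. *Pressure.* Let $p(F)$ be the topological pressure of $F$ for the flow on $\Lambda$. We use the following classical facts [2, 4, 13, 18].

PROPOSITION 2.2.

1. *There is $\eta_0>0$ with the following property. If $x,y\in\Lambda$, $\alpha$ is continuous and $\operatorname{dist}(\varphi_tx,\varphi_{\alpha(t)}y)\le\eta_0$ for all $t\in\mathbb R$, then $x$ and $y$ lie on one orbit. In particular, the closed orbits form a separated family.*
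2. *If $F$ is continuous and $p(F)<0$, a separated family of segments in $\mathcal N$ satisfies $\sum_{|\gamma|\ge T}e^{\int_\gamma F}\le Ce^{-cT}$. The constants depend only on $F$ and $\eta$.*
3. *Let $F$ be Hölder with $p(F)=0$. Every segment in $\Lambda$ satisfies $\int_\gamma F\le C-c|\gamma|$, so $p(2F)<0$. A separated family in $\Lambda$ satisfies $\sum_{T\le|\gamma|\le T+1}e^{\int_\gamma F}\le C$. For large $T$, the closed orbits satisfy $\sum_{T\le|\gamma|\le T+C}e^{\int_\gamma F}\ge c/T$.*

In statement 2 the segments may leave $\Lambda$. This case follows from the usual proof of the variational principle, since an invariant measure carried by $\mathcal N$ is carried by $\Lambda$.

2.3. *Time changes and zeta functions.* For smooth $f>0$, the field $X/f$ has the same orbits as $X$, and it traverses $\gamma$ in time $\ell(\gamma)=\int_\gamma f$. Fix a real $V\in C^\infty(\mathcal M)$. We treat two kinds of weight $W$, each with a potential $U$ such that $W(\gamma)\asymp e^{\int_\gamma U}$:

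- (I) $W(\gamma)=e^{\int_\gamma V}$ and $U=V$.
- (II) $W(\gamma)=e^{\int_\gamma V}/|\det(I-P_\gamma)|$ and $U=V-J^u$, where $P_\gamma$ is the linearized Poincaré map.

DEFINITION 2.3. For large $\operatorname{Re}s$, put

$$\zeta_f(s)=\exp\sum_{\gamma\ \mathrm{closed}}\frac{W(\gamma)}{\mu(\gamma)}e^{-s\ell(\gamma)}.\tag{2.1}$$

For any Hölder $U$, define $\beta(f)$ by

$$p\big(2U-2\beta(f)f\big)=0.\tag{2.2}$$

By Abramov's formula, $\beta(f)$ is half the pressure of $2U/f$ for the flow of $X/f$. For $V=0$, case (I) is the Ruelle zeta function, and $\beta(f)=h/2$ with $h$ the entropy of $X/f$ on $\Lambda$. For $V=0$ in case (II), the poles of $\zeta_f$ are the Pollicott–Ruelle resonances.

2.4. *Random time changes.* For large $j$, let $\{x_{j,i}\}_i$ be a maximal $e^{-j}$-separated subset of $\mathcal M$. Let $\psi_{j,i}$ be a rescaled smooth bump with values in $[0,1]$, equal to $1$ within distance $2e^{-j}$ of $x_{j,i}$ and to $0$ beyond distance $3e^{-j}$.

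DEFINITION 2.4. Fix any smooth $f_0>0$ and any sufficiently large $j_0$. Let the $\omega_{j,i}$ be independent, with a common $C^\infty$ density supported in $[0,1]$. Put

$$f=f_0+\sum_{j\ge j_0}e^{-j^{3/2}}\sum_i\omega_{j,i}\psi_{j,i}.\tag{2.3}$$

We write $\mathbb E_j$ and $\mathbb P_j$ for integration over the variables of level $j$ alone.

Level $j$ has $C^k$ norm $O(e^{kj-j^{3/2}})$. Thus $f$ ranges over a bounded subset of $C^\infty$, and $f\to f_0$ in $C^\infty$ as $j_0\to\infty$. An almost sure property is therefore dense.

When proving an almost sure statement about a rational number $\sigma_0>\beta(f)$, we may assume that there is a nonrandom Hölder function $F$ with

$$p(F)<0,\qquad 2U-2\sigma f\le F\quad\text{for all }\omega\text{ and all }\sigma\ge\sigma_0.\tag{2.4}$$

Indeed, let $f_l$ be the sum (2.3) stopped at level $l$, and let $\varepsilon_l\to0$ bound the remainder uniformly. If $\sigma_0>\beta(f)$, then $2U-2\sigma_0f_l+2|\sigma_0|\varepsilon_l$ has negative pressure for some $l$. For each $l$, this event depends only on the levels up to $l$. Conditionally on those levels, $f$ is again of the form (2.3).

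2.5. *Transfer operators.* The construction uses differential forms as in [22] and mixed boundary conditions as in [23].

2.5.1. *Words.* Choose finitely many disjoint closed discs transverse to $X$ whose interiors meet every orbit of $\Lambda$ [3], and call their union $\mathcal S$. Successive visits to $\mathcal S$ are at least some $t_0>0$ apart. Choose a smooth $\rho:\mathcal S\to[0,1]$, supported in the interiors, such that orbits of $\Lambda$ visit $\{\rho=1\}$ with gaps less than some $t_1$.

For small $r>0$, choose a finite set $\mathcal A\subset\Lambda\cap\operatorname{supp}\rho$ and smooth functions $\rho_a\ge0$, $a\in\mathcal A$, supported within distance $r$ of $a$. We require $\sum_a\rho_a\le\rho$, with equality on $\Lambda\cap\mathcal S$.

An *edge* $e:a\to b$ is a smooth branch $g_e(z)=\varphi_{t_e(z)}z$ of the transition from $\mathcal S$ to $\mathcal S$ that sends some point of $\operatorname{supp}\rho_a$ into $\operatorname{supp}\rho_b$ in a time in $(0,t_1]$. It is defined on a ball around $a$ whose radius does not depend on $r$. Let $\gamma_e(z)$ be the corresponding segment, and put

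$$\chi_e(z)=\rho_b(g_ez)\prod_{z'}(1-\rho(z')),$$

where $z'$ runs over the intermediate visits of $\gamma_e(z)$ to $\mathcal S$. This function is smooth and supported within distance $Cr$ of $a$. By telescoping, the sum of $\chi_e$ over the edges leaving $a$ is at most $1$.

Near each $a$, use coordinates $z=(x,y)\in\mathbb R^{d_u}\times\mathbb R^{d_s}$ given by the splitting $T_a\mathcal S\cong E^u\oplus E^s$ and an adapted metric. Then

$$g_e(x,y)=(A_e^ux,A_e^sy)+\mathcal E_e(x,y),\qquad \|(A_e^u)^{-1}\|,\ \|A_e^s\|\le\theta_0<1,$$

with $\theta_0$ independent of $r$. Cut $\mathcal E_e$ off at scale $\sqrt r$. This defines $g_e$ on $\mathbb R^d$, leaves it unchanged near $\operatorname{supp}\chi_e$, and gives $\|\mathcal E_e\|_{C^1}\to0$ as $r\to0$. We fix $r$ small.

A *word* $w=e_1\cdots e_n$ is a path of edges. Put $z_i=(x_i,y_i)=g_{e_i}z_{i-1}$, $g_wz_0=z_n$ and $\chi_w=\prod_i\chi_{e_i}(z_{i-1})$. Where $\chi_w\ne0$, the $z_i$ lie on a true segment $\gamma_w\subset\mathcal N$ of duration comparable to $n$. The orbit equations can be written as

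$$x_{i-1}=(A^u_{e_i})^{-1}\big(x_i-\mathcal E^u_{e_i}(z_{i-1})\big),\qquad y_i=A^s_{e_i}y_{i-1}+\mathcal E^s_{e_i}(z_{i-1}).$$

The right sides define a contraction in the supremum norm, with derivatives of every order bounded independently of $w$. Hence $v=(x_n,y_0)$ determines the orbit uniquely, and each derivative of $z_i$ in $v$ is bounded uniformly in $i$ and $w$. The invariant cones around the two coordinate planes give

$$\Big\|\frac{\partial y_n}{\partial x_n}\Big\|,\Big\|\frac{\partial x_0}{\partial y_0}\Big\|\le\kappa,\qquad\Big\|\frac{\partial x_0}{\partial x_n}\Big\|,\Big\|\frac{\partial y_n}{\partial y_0}\Big\|\le\theta^n,\qquad\text{with }\kappa+\sqrt\theta<1.\tag{2.5}$$

For fixed $a,b,v$, the distinct segments $\gamma_w$ with $w:a\to b$ and $\chi_w\neq0$ form a separated family, with a uniform $\eta$. Indeed, a member very close to $\gamma_w$ solves the orbit equations of $w$ with the same $v$, so it equals $\gamma_w$.

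If $w$ is a closed word, the same contraction shows that $z\mapsto g_wz-z$ is a diffeomorphism of $\mathbb R^d$. We evaluate $\chi_w$ and $\gamma_w$ at its zero and put

$$Z_N(s)=\sum_{w\ \mathrm{closed},\ |w|=N}\chi_wW(\gamma_w)e^{-s\ell(\gamma_w)}.$$

For large $\operatorname{Re}s$ we have

$$\log\zeta_f(s)=\sum_{N\ge1}Z_N(s)/N.\tag{2.6}$$

To see this, follow a closed orbit $\gamma$ through all its $\mu(\gamma)$ turns. Independently mark each visit $z\in\mathcal S$ by $a$ with probability $\rho_a(z)$, leaving it unmarked with probability $1-\rho(z)$. Marks occur with gaps less than $t_1$. A marking with a choice of initial mark gives a closed word $w$, and the probability of the marking is $\chi_w$. Each word arises $\mu(\gamma)$ times. Hence $\sum_{w:\gamma_w=\gamma}\chi_w/|w|=1/\mu(\gamma)$, which is (2.6).

2.5.2. *Matrix entries.* Place each chart in a torus $(\mathbb R/2\pi\mathbb Z)^d$. In case (I), let $u=(u_a)$ be a collection of square integrable differential forms of mixed degree. Put $\epsilon_e=\operatorname{sign}\det A_e^u$ and

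$$(\mathcal L_su)_a=\sum_{e:a\to b}\epsilon_e\,\chi_e\,e^{\int_{\gamma_e}(V-sf)}\,g_e^*u_b.$$

Let $\mathcal L_{s,+}$ be the restriction to degrees congruent to $d_u$ modulo $2$, and $\mathcal L_{s,-}$ the restriction to the other degrees. In case (II), use functions only, with $\epsilon_e=1$, $\mathcal L_{s,+}=\mathcal L_s$ and $\mathcal L_{s,-}=0$.

We work in the basis of Fourier modes times coordinate forms, and write $\operatorname{tr}^\flat$ for the sum of the diagonal entries. Then

$$Z_N(s)=\operatorname{tr}^\flat\mathcal L_{s,+}^N-\operatorname{tr}^\flat\mathcal L_{s,-}^N.\tag{2.7}$$

Indeed, Fourier inversion in the variable $g_wz-z$ evaluates the coefficient of each closed word at its fixed point and divides it by $|\det(I-Dg_w)|$. In case (I), the alternating sum over degrees contributes $(-1)^{d_u}\det(I-Dg_w)$. This has sign $\prod_i\epsilon_{e_i}$, as one sees by deforming the matrices $D\mathcal E_{e_i}$ to zero.

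Changing variables from $z_0$ to $v$, an entry of $\mathcal L_s^n$ with row frequency $k$ and column frequency $k'$ takes the form

$$(2\pi)^{-d}\sum_{w:a\to b,\ |w|=n}\int\chi_w\,Q_w\,e^{\int_{\gamma_w}(V-sf)}\,e^{i(k'\cdot z_n-k\cdot z_0)}\,dv.\tag{2.8}$$

Up to sign, $Q_w$ is a minor of $Dg_w$ times $\det(\partial z_0/\partial v)$. It is therefore a maximal minor of the Jacobian of $v\mapsto(z_0,z_n)$, and it is uniformly bounded together with each of its derivatives. In case (II), $|Q_w|=|\det(\partial x_0/\partial x_n)|$, which is at most $Ce^{-\int_{\gamma_w}J^u}$ by the usual bounded distortion estimate [4]. In both cases,

$$|Q_w|\,e^{\int_{\gamma_w}V}\le Ce^{\int_{\gamma_w}U}\qquad\text{where }\chi_w\ne0.\tag{2.9}$$

2.6. *Three lemmas.* Fix a half-plane $\operatorname{Re}s\ge\sigma_*$. For a frequency $k=(k_u,k_s)$, put $|k|=\max(|k_u|,|k_s|)$. The first lemma is a quantitative form of the splitting of Baladi and Tsujii [1].

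LEMMA 2.5. *There is a constant $C_0$ with the following property. Let $n\ge1$, $1<R\le\theta^{-n/2}$ and $\Theta\ge2$, and let $K$ be an integer with $R^{K-6d}\ge\Theta^3$. After conjugation by a diagonal matrix depending only on $R$ and $\Theta$, the matrix of $\mathcal L_s^n$ equals $L^0+L^1+L^2$, where:*

1. *$L^0$ consists of the entries of $\mathcal L^n_s$ with $|k|,|k'|<R^2$, unchanged.*
2. *$L^1$ is strictly triangular for an order depending only on $R$, and $\|L^1\|\le2e^{C_0n}/\Theta$.*
3. *$L^2$ has trace norm at most $C_Kn^K(1+|s|)^Ke^{C_0n}/\Theta$.*

PROOF. Put $\iota(k)=0$ if $|k|<R^2$. If $R^{l+1}\le|k|<R^{l+2}$ with $l\ge1$, put $\iota(k)=l$ when $|k_u|\ge|k_s|$, and $\iota(k)=-l$ otherwise. The conjugation multiplies the $(k,k')$ entry by $\Theta^{\iota(k')-\iota(k)}$.

Let $L^1$ consist of the entries with $\iota(k')<\iota(k)$. Before conjugation, the entries with a given value of $\iota(k)-\iota(k')$ form an orthogonal sum of blocks of $\mathcal L_s^n$. Its norm is at most $\|\mathcal L_s^n\|_{L^2}\le e^{C_0n}$. Summing a geometric series gives statement 2.

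The remaining entries outside $L^0$ have $\iota(k')\ge\iota(k)$ and $l:=\max(|\iota(k)|,|\iota(k')|)\ge1$. Hence $\iota(k')=l$ or $\iota(k)=-l$. Let $\Phi=k'\cdot z_n-k\cdot z_0$. In the first case, (2.5) gives

$$|\partial\Phi/\partial x_n|\ge(1-\kappa)|k'|-\theta^n|k|\ge(1-\kappa-\sqrt\theta)R^{l+1}.$$

In the second case the same bound holds for $\partial\Phi/\partial y_0$. All derivatives of $\Phi$ are $O(R^{l+2})$. Each integration by parts in (2.8) therefore gains a factor $R^{l+2}/R^{2l+2}=R^{-l}$.

By the Leibniz rule, the $C^K$ norms of the amplitudes, summed over $w$, are at most $C_Kn^K(1+|s|)^Ke^{C_0n}$. Here $C_0$ does not depend on $K$, since at most $K$ factors of each product are differentiated. There are $O(R^{6dl})$ entries for each $l$, and conjugation multiplies each by at most $\Theta^{2l}$. The trace norm is at most the sum of the moduli of the entries, and $\sum_{l\ge1}(R^{6d-K}\Theta^2)^l\le2/\Theta$. This gives statement 3. □

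LEMMA 2.6. *Let $0<\varepsilon\le\frac12\log(1/\theta)$. Let $\Xi_n(s)$ be the sum of the moduli of all entries with $|k|,|k'|<e^{2\varepsilon n}$ of the operators $\mathcal L_s^{n'}$, $n\le n'<2n$. There is $K=K(\varepsilon)$ such that, for large $n$ and all $N\ge n$,*

$$|Z_N(s)|\le\big(\Xi_n(s)+(1+|s|)^Ke^{-n}\big)^{\lfloor N/n\rfloor}.\tag{2.10}$$

PROOF. Write $\mathcal L_s^N$ as a product of $\lfloor N/n\rfloor$ powers with exponents in $[n,2n)$. Apply Lemma 2.5 to each, with $R=e^{\varepsilon n}$ and $\Theta=e^{(2C_0+2)n}$, and expand the product. Conjugation does not change diagonal entries, and the product of the triangular parts has zero diagonal. Every other term has a factor of trace class. Bound it by the product of the operator norms of its factors $L^1$ and the trace norms of its other factors, and use (2.7). □

The continuation in the next lemma is known [9, 14]. We include the proof because we need the growth bound.

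LEMMA 2.7. *The function $\zeta_f$ is meromorphic on $\mathbb C$. If it has finitely many zeros and poles in $\operatorname{Re}s>\sigma$, then for each $\varepsilon>0$ the function $\zeta_f'/\zeta_f$ is bounded by a power of $|\operatorname{Im}s|$ for $\operatorname{Re}s\ge\sigma+\varepsilon$ and large $|\operatorname{Im}s|$.*

PROOF. Apply Lemma 2.5 with $n=1$, $R=\theta^{-1/2}$ and $\Theta=4e^{C_0}$, so that $\|L^1\|\le1/2$. On each of the two summands put

$$D_\pm(s)=\det\big(I-(I-L^1)^{-1}(L^0+L^2)\big).$$

These functions are holomorphic and bounded by $\exp(C(1+|s|)^K)$ in $\operatorname{Re}s>\sigma_*$. Since the powers of $L^1$ have zero diagonal, they equal $\exp(-\sum_N\operatorname{tr}^\flat\mathcal L_{s,\pm}^N/N)$ for large $\operatorname{Re}s$. Thus $\zeta_f=D_-/D_+$, and $\sigma_*$ is arbitrary.

Now use discs of a large fixed radius, centered on a vertical line where $|\log D_\pm|\le1$. Jensen's formula and Landau's lemma ([24], Section 3.9) show that $D_\pm'/D_\pm=\sum_z(s-z)^{-1}+O(|s|^K)$ in the concentric disc of a quarter of the radius. The sum is over the $O(|s|^K)$ zeros in the disc of half the radius. On subtracting, the terms with $\operatorname{Re}z>\sigma$ cancel when $|\operatorname{Im}s|$ is large. Each remaining term is at most $1/\varepsilon$. □

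**3. Counting matches between orbits.** In this section $T$ is large, all durations lie between $t_0$ and $CT$, and $\log(1/\delta)\asymp T^{2/3}$. Constants may depend on those implied in these assumptions. Choose $L>0$ such that $\varphi_t$ is $e^{L|t|}$-Lipschitz, and define $m\asymp T^{2/3}$ by $e^{Lm}=\delta^{-1/2}$.

DEFINITION 3.1. A *tuple* is a list of one or two segments. Two tuples *match* if each, as a subset of $\mathcal M$, lies within distance $\delta$ of the other.

We first show that every tuple has few partners.

LEMMA 3.2. *The segments lying within distance $\delta$ of a given tuple can be divided into at most $\exp(CT^{1/3}\log T)$ classes, such that any two segments in a class are $T^{-1/2}$-close.*

PROOF. Let $\gamma$ be such a segment. For each integer $0\le i\le|\gamma|/m$, choose a point of the tuple within $\delta$ of $\gamma(im)$. Record the segment containing this point, and its time parameter rounded to a multiple of $1/T$. Record also $|\gamma|$, rounded in the same way. There are at most $(CT^2)^{CT/m}$ records.

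A displacement along the flow is not amplified. Hence the record determines $\gamma(im+t)$, for $0\le t\le m$, up to an error $\delta^{1/2}+C/T$. □

Next we show that most closed orbits have no partner. Fix $0<t_*<t_0$ with $t_*\|X\|_\infty<\eta_0/2$.

DEFINITION 3.3. A tuple of closed orbits has a *shift-match* if $\operatorname{dist}(\gamma_i(t),\gamma_{i'}(t'))\le\delta^{3/4}$ for some $i,i',t,t'$, where either $i\ne i'$, or $i=i'$ and $\operatorname{dist}(t-t',|\gamma_i|\mathbb Z)\ge t_*$. Otherwise the tuple is *simple*.

The orbits of a simple tuple are primitive and distinct.

LEMMA 3.4. *A closed orbit $\gamma'$ within distance $\delta$ of a simple tuple is a member of the tuple or a repetition of one.*

PROOF. For each $u\in\mathbb Z$, choose $\gamma_{i(u)}(\alpha(u))$ within $\delta$ of $\gamma'(u)$. The points $\gamma_{i(u)}(\alpha(u)+1)$ and $\gamma_{i(u+1)}(\alpha(u+1))$ are within $C\delta$ of each other. By simplicity, $i(u)$ is constant, and the times can be chosen with $|\alpha(u+1)-\alpha(u)-1|<t_*$. Interpolate $\alpha$ linearly and apply Proposition 2.2(1). □

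The following is a version for flows of the first moment bounds (3.15) and (5.3) of [6]. For a tuple $\Gamma$, the integral $\int_\Gamma$ is the sum over its members.

PROPOSITION 3.5. *Let $F$ be Hölder with $p(F)=0$. The sum of $e^{\int_\Gamma F}$ over the nonsimple tuples of closed orbits with durations in $[cT,CT]$ is at most $e^{-c'T^{2/3}}$, for some $c'>0$ and large $T$.*

PROOF. Consider first one orbit. Choose its base point so that $\operatorname{dist}(\gamma(0),\gamma(u))\le\delta^{3/4}$ with $t_*\le u\le|\gamma|/2$. Then

$$\operatorname{dist}(\gamma(t),\gamma(t+u))\le\delta^{1/4}\qquad(0\le t\le m).$$

If the two pieces overlap, we iterate this inequality. In every case, for $t\in[u,u+m]$ the point $\gamma(t)$ is within $Cm\delta^{1/4}$ of $\gamma(t\bmod u)$.

Delete the piece $[u,u+m]$ and keep the segment $\gamma|_{[u+m,\,u+|\gamma|]}$. This segment contains a copy of $\gamma|_{[0,u]}$. Group the orbits according to the values of $u$ and $|\gamma|$ rounded to multiples of $T^{-2}$. Within a group, if two kept segments are $\eta$-close, then the whole orbits are $(\eta+o(1))$-close, and so they coincide for small $\eta$. The kept segments of a group are therefore separated.

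By Proposition 2.2(3), their total weight is $O(1)$, and a deleted piece has weight at most $Ce^{-cm}$. There are $O(T^6)$ groups, which proves the bound for one orbit.

All closed orbits in the given range have total weight $O(T)$. This handles pairs in which one member is itself nonsimple. If the shift-match is between $\gamma_1$ and $\gamma_2$, fix $\gamma_1$, the rounded time of the match on it, and the rounded value of $|\gamma_2|$. Delete from $\gamma_2$ the piece of length $m$ that follows $\gamma_1$. The kept segments are again separated, and the total weight is at most $T^Ce^{-cm}$. □

**4. Second moment of orbit sums.** We now show that only matching tuples are correlated. Let $\nu$ be a large frequency, let $T\asymp\log\nu$, and put

$$j=\big\lfloor(\tfrac12\log\nu)^{2/3}\big\rfloor,\qquad\delta=4e^{-j}.\tag{4.1}$$

Then $\nu^{-1/2}\le e^{-j^{3/2}}\le\nu^{-1/3}$, and Section 3 applies.

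Let $\mathcal G$ be a family of at most $\nu^C$ segments with durations in $[t_0,CT]$. We call it *thin* if any set of pairwise $T^{-1/2}$-close members has at most $\nu^{o(1)}$ elements. Separated families satisfy the size bound and are thin. Consider variables

$$Y_\gamma=c_\gamma(\ell(\gamma))\,e^{-i\nu\ell(\gamma)},\qquad Y_\Gamma=\prod_{\gamma\in\Gamma}Y_\gamma.$$

We assume that $\mathcal G$ and the smooth functions $c_\gamma$ do not depend on level $j$, and that $|c_\gamma^{(l)}|\le C_l\nu^C$ on the range of $\ell(\gamma)$ for every $l\ge0$.

PROPOSITION 4.1. *For every $K$, the following hold.*

1. *If $\Gamma$ and $\Gamma'$ do not match, then $\mathbb E_j(Y_\Gamma\overline{Y_{\Gamma'}})=O(\nu^{-K})$.*
2. *If $\mathcal G$ is thin, then*

$$\mathbb E_j\Big|\sum_{\gamma\in\mathcal G}Y_\gamma\Big|^2\le\nu^{o(1)}\sum_{\gamma\in\mathcal G}\mathbb E_j|Y_\gamma|^2+O(\nu^{-K}).\tag{4.2}$$

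PROOF. By symmetry, suppose that a point of $\Gamma'$ is farther than $\delta$ from $\Gamma$. Choose $x_{j,i}$ within $e^{-j}$ of that point. Then $\int_\Gamma\psi_{j,i}=0$ and $\int_{\Gamma'}\psi_{j,i}\ge ce^{-j}$. As a function of $t=\omega_{j,i}$, the product $Y_\Gamma\overline{Y_{\Gamma'}}$ has the form $G(t)e^{i\lambda t}$, where

$$\lambda\ge c\,\nu\, e^{-j^{3/2}}e^{-j}\ge\nu^{1/3},\qquad|G^{(l)}|\le C_l\nu^C.$$

The density of $t$ is smooth and compactly supported. Repeated integration by parts gives statement 1.

For statement 2, expand the square and discard the pairs that do not match. By Lemma 3.2, each member matches at most $\nu^{o(1)}$ others. On these pairs use $2|Y_\gamma Y_{\gamma'}|\le|Y_\gamma|^2+|Y_{\gamma'}|^2$. □

**5. The critical line.** The second moment bound, combined with Lemma 2.6, excludes zeros and poles of high frequency to the right of $\beta(f)$. The Paley–Zygmund inequality, used as in [6], shows that this abscissa cannot be lowered.

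THEOREM 5.1. *Let $f$ be the random time change (2.3), and let $W$ be a weight of type (I) or (II). Almost surely, for every $\varepsilon>0$:*

1. *$\zeta_f$ has finitely many zeros and poles in $\operatorname{Re}s>\beta(f)+\varepsilon$.*
2. *The set of zeros and poles of $\zeta_f$ in $\operatorname{Re}s>\beta(f)-\varepsilon$ is infinite.*

PROOF. 1. *Upper bound.* Fix rationals $\sigma_0<\sigma_1$ and assume (2.4). Fix $\sigma_2>\sigma_1$ such that (2.6) converges absolutely on $\operatorname{Re}s\ge\sigma_2$ for all $\omega$. For a large integer $\nu$, put $n=\lceil B\log\nu\rceil$, with $B$ to be chosen, and

$$\mathcal R_\nu=\{s:\sigma_1\le\operatorname{Re}s\le\sigma_2+1,\ |\operatorname{Im}s-\nu|\le1\}.$$

Consider an entry (2.8) of $\mathcal L_s^{n'}$ with $n\le n'<2n$. For fixed $v$, collect the words that give the same segment. The integrand becomes $\sum_\gamma b_\gamma e^{-s\ell(\gamma)}$, summed over a separated family. The $b_\gamma$ are nonrandom. They satisfy $|b_\gamma|\le Ce^{\int_\gamma U}$, by (2.9) and because the $\chi_w$ at a given starting point sum to at most $1$.

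Apply (4.2) at frequency $\operatorname{Im}s$, then (2.4) and Proposition 2.2(2), and integrate over the bounded range of $v$. The expected modulus of the entry is at most

$$\nu^{o(1)}e^{-c_0n}.\tag{5.1}$$

This is uniform in the entry and in $s$ in a fixed-size neighborhood of $\mathcal R_\nu$. The constant $c_0\in(0,1]$ comes from Proposition 2.2(2) alone, so it does not depend on $B$.

In Lemma 2.6 choose $\varepsilon\le c_0/(8d)$. This fixes $K$. The sum $\Xi_n$ has $O(ne^{4d\varepsilon n})$ terms, each the modulus of an entire function. The mean value inequality and (5.1) give

$$\mathbb E\sup_{\mathcal R_\nu}\Xi_n\le\nu^{o(1)}e^{-c_0n/2}.$$

Now choose $B>\max(8/c_0,4K)$. By Markov's inequality and the Borel–Cantelli lemma, almost surely $\sup_{\mathcal R_\nu}\Xi_n\le e^{-c_0n/4}$ for all large $\nu$. Also $(1+|s|)^Ke^{-n}\le e^{-n/2}$ on $\mathcal R_\nu$. Therefore (2.10) yields

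$$\sup_{\mathcal R_\nu}|Z_N|\le e^{-c_0N/10}\qquad(N\ge n).\tag{5.2}$$

The series (2.6) thus converges uniformly on $\mathcal R_\nu$, and $\zeta_f$ has no zero or pole there. Negative frequencies follow by complex conjugation, and bounded frequencies are covered by Lemma 2.7. This proves statement 1.

2. *Large orbit sums.* Fix an integer $B\ge1$. For large integers $T$, put $\nu=e^{T/B}$ and define $j$ by (4.1). Let $\beta_j$ be the value of $\beta$ when level $j$ is removed from $f$, and put $s_T=\beta_j+i\nu$. Choose $\phi\in C_c^\infty(1,3/2)$ equal to $1$ on $[1.1,1.4]$, and set

$$S_T=\sum_\gamma Y_\gamma,\qquad Y_\gamma=\frac{W(\gamma)\ell(\gamma)}{\mu(\gamma)}\,\phi\Big(\frac{\ell(\gamma)}T\Big)e^{-s_T\ell(\gamma)}.$$

We sum over the closed orbits for which $Y_\gamma\ne0$ for some value of level $j$. No primitive orbit in this family has a proper repetition in it.

Fix $\omega$ and put $F=2U-2\beta(f)f$, so that $p(F)=0$. Varying level $j$ changes each $\ell(\gamma)$ by $O(T\nu^{-1/3})$, and $\beta_j-\beta(f)=O(\nu^{-1/3})$. Hence $|Y_\gamma|^2\le CT^2e^{\int_\gamma F}$ for all values of that level, and $\mathcal D_T=\sum_\gamma|Y_\gamma|^2$ varies by $o(1)$. Moreover $\mathcal D_T\ge cT^2$. This follows from Proposition 2.2(3) for the flow of $X/f$, since nonprimitive orbits are negligible by Proposition 3.5.

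Expand $\mathbb E_j|S_T|^2$ and $\mathbb E_j|S_T|^4$ as sums over two tuples. By Proposition 4.1(1), only matching tuples matter. By Lemma 3.4, a simple tuple matches only its own reorderings. In all other matching pairs both tuples are nonsimple. By Lemma 3.2 and Proposition 3.5, these pairs contribute at most

$$T^C\exp\big(CT^{1/3}\log T-cT^{2/3}\big)=o(1).$$

Consequently

$$\mathbb E_j|S_T|^2=(1+o(1))\mathcal D_T,\qquad\mathbb E_j|S_T|^4\le(2+o(1))\mathcal D_T^2.$$

The Paley–Zygmund inequality gives $\mathbb P_j(|S_T|\ge1)\ge1/9$ for all large $T$.

Let $E$ be the event that $|S_T|\ge1$ for infinitely many $T$. Since $j\to\infty$, Fatou's lemma shows that $E$ has conditional probability at least $1/9$ given any finite number of levels. By Lévy's zero–one law, $\mathbb P(E)=1$. This holds simultaneously for all integers $B$.

3. *Lower bound.* Suppose that $\zeta_f$ has finitely many zeros and poles in $\operatorname{Re}s>\beta(f)-2\varepsilon$. Decreasing $\varepsilon$, we may assume that none has real part $\beta(f)-\varepsilon$. Put $\hat\phi_T(z)=\int\phi(t/T)e^{zt}\,dt$. For every $K$,

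$$|\hat\phi_T(z)|\le C_KT(1+|z|)^{-K}\max\big(e^{T\operatorname{Re}z},e^{2T\operatorname{Re}z}\big).$$

Laplace inversion gives

$$S_T=-\frac1{2\pi i}\int_{\operatorname{Re}s=\sigma_2}\frac{\zeta_f'}{\zeta_f}(s)\,\hat\phi_T(s-s_T)\,ds.$$

By Lemma 2.7 we may move the line to $\operatorname{Re}s=\beta(f)-\varepsilon$. The new integral and the finitely many residues give

$$|S_T|\le CT\nu^{C_1}e^{-\varepsilon T/2}+C_KT\nu^{-K}e^{C_1T},$$

where $C_1$ does not depend on $B$ or $K$. Take $B>2C_1/\varepsilon$ and then $K>BC_1$. We obtain $S_T\to0$, which contradicts step 2. □

We turn to the number $\pi_f(T)$ of primitive closed orbits of $X/f$ with period at most $T$. Take $W=1$, so that $\beta(f)=h/2$.

THEOREM 5.2. *Almost surely, the following holds for every $\varepsilon>0$. Let $s_1,\dots,s_q$ be the poles and zeros of $\zeta_f$ in $\operatorname{Re}s>h/2+\varepsilon$, and let $n_i$ be their orders, counted negatively for zeros. Then*

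$$\pi_f(T)=\sum_{i=1}^qn_i\int_1^T\frac{e^{s_it}}t\,dt+O\big(e^{(h/2+\varepsilon)T}\big).\tag{5.3}$$

*No finite sum of this form approximates $\pi_f(T)$ with error $O(e^{(h/2-\varepsilon)T})$.*

PROOF. Use the notation of step 1 above, with $\sigma_1<h/2+\varepsilon/2$. For $N<n$, the sum $Z_N$ runs over closed orbits with nonrandom coefficients in $[0,N]$. By (4.2), (2.4) and the mean value inequality,

$$\mathbb E\sup_{\mathcal R_\nu}\sum_{N<n}|Z_N|\le\nu^{o(1)}.$$

Together with (5.2), this shows that almost surely $\sum_\nu\nu^{-1-\eta}\sup_{\mathcal R_\nu}|\log\zeta_f|<\infty$ for every $\eta>0$, the sum being over large $\nu$. Choose $\sigma\in(\sigma_1,h/2+\varepsilon/2)$ such that the line $\operatorname{Re}s=\sigma$ contains no zero or pole. Cauchy's estimate gives

$$\int_{\operatorname{Re}s=\sigma}\Big|\frac{\zeta_f'}{\zeta_f}(s)\Big|\frac{|ds|}{|s|^{1+\eta}}<\infty.\tag{5.4}$$

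It also gives $\zeta_f'/\zeta_f=o(|s|^2)$ at infinity in the strip $\sigma\le\operatorname{Re}s\le\sigma_2$.

Put $\Psi(T)=\sum_{\ell(\gamma)\le T}\ell(\gamma)/\mu(\gamma)$ and $\Delta=\pm e^{-hT}$. Perron's formula reads

$$\frac1\Delta\int_T^{T+\Delta}\Psi(t)\,dt=-\frac1{2\pi i}\int_{\operatorname{Re}s=\sigma_2}\frac{\zeta_f'}{\zeta_f}(s)\,e^{sT}\,\frac{e^{s\Delta}-1}{\Delta s^2}\,ds.$$

For $0<\eta<1$, the last fraction is $O(|\Delta|^{-\eta}|s|^{-1-\eta})$. Move the line to $\operatorname{Re}s=\sigma$ and use (5.4) with $h\eta<\varepsilon/2$. Since $\Psi$ is nondecreasing, the two signs of $\Delta$ bound it from both sides. Residues with real part at most $h/2+\varepsilon$ are absorbed in the error, and we get

$$\Psi(T)=\sum_{i=1}^qn_i\frac{e^{s_iT}}{s_i}+O\big(e^{(h/2+\varepsilon)T}\big).$$

Nonprimitive orbits contribute $O(Te^{hT/2})$ to $\Psi$. Partial summation gives (5.3).

Finally, suppose that an expansion holds with error $O(e^{(h/2-\varepsilon)T})$, where we may take $\varepsilon<h/6$. Then $G(s)=\sum_{\mu(\gamma)=1}\ell(\gamma)e^{-s\ell(\gamma)}$ extends to $\operatorname{Re}s>h/2-\varepsilon$ with finitely many poles. So does $-\zeta_f'/\zeta_f(s)=\sum_{l\ge1}G(ls)$. This contradicts Theorem 5.1(2). □

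**6. Exponential mixing.** For correlations we allow any Hölder potential and use symbolic dynamics in place of the operators $\mathcal L_s$.

THEOREM 6.1. *Fix a Hölder function $U$. Almost surely, the equilibrium state of $U/f$ for the flow of $X/f$ on $\Lambda$ has exponentially decaying correlations for Hölder observables.*

The choice $U=0$ gives the measure of maximal entropy. If $\Lambda$ is an attractor, $U=-J^u$ gives the SRB measure.

We recall the results needed. By [3, 4], the flow is a bounded-to-one Hölder factor of a suspension over a transitive subshift of finite type. The factor map preserves pressure and is an isomorphism for Hölder equilibrium states. Let $\Pi$ be the coding map from the subshift to the Markov sections. The same map codes $X/f$.

The integral of $U-sf$ over one return is cohomologous to a function of the future, through a function affine in $s$ [18]. Let $M_s$ be the associated Ruelle operator. It acts on Lipschitz functions for a symbolic metric with parameter $\vartheta<1$, chosen so that all these functions are Lipschitz. We denote the norm by $\|\cdot\|_\vartheta$.

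Define $\lambda$ by $p(U-\lambda f)=0$. By the criterion of Pollicott and Dolgopyat [7, 19], exponential mixing follows from the bound

$$\|M_s^k\|_\vartheta\le|\operatorname{Im}s|^Ce^{-ck}\qquad(k\ge0)\tag{6.1}$$

for all $s$ with $\operatorname{Re}s$ in a neighborhood of $\lambda$ and $|\operatorname{Im}s|$ large.

PROOF OF THEOREM 6.1. Proposition 2.2(3) gives $\beta(f)<\lambda$. We may therefore assume (2.4) and use the rectangles $\mathcal R_\nu$ with $\sigma_0<\sigma_1<\lambda<\sigma_2$. Given $\eta>0$, let $s\in\mathcal R_\nu$ have real part close enough to $\lambda$. The Lasota–Yorke inequality [18] then gives

$$\|M_s^ku\|_\vartheta\le Ce^{\eta k}\big(\nu\|u\|_\infty+\vartheta^k\|u\|_\vartheta\big).\tag{6.2}$$

Put $n=\lceil B\log\nu\rceil$ and $l=\lceil\varepsilon n\rceil$. For each word $b$ of length $l$, fix a future $x_b$ beginning with $b$. For each symbol, fix an admissible past. An admissible sequence $wx_b$ with $|w|=n$ then determines a segment $\gamma_{w,b}$ consisting of $n$ returns. Group these segments according to $b$ and the first and last $l$ symbols of $w$, and put

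$$\Xi'_n(s)=\sum_{\text{groups}}\Big|\sum_{\gamma\in\text{group}}e^{\int_\gamma(U-sf)}\Big|.$$

In the sum defining $M_s^nu(x)$, replace $x$ by the appropriate $x_b$, and freeze $u$ and the two coboundary terms on each group. This gives

$$\|M_s^nu\|_\infty\le C\big(\Xi_n'(s)+\nu\vartheta^le^{\eta n}\big)\|u\|_\vartheta.$$

Combining it with (6.2), we obtain

$$\|M_s^{2n}\|_\vartheta\le C\nu^2e^{2\eta n}\big(\Xi_n'(s)+\vartheta^l\big).\tag{6.3}$$

We check that each group, indexed by its words, is thin for $T=\log\nu$. Suppose that $\Pi$ is at most $K_0$-to-one, and fix $k$. By compactness, the preimage of any sufficiently small ball meets at most $K_0$ cylinders of length $k$. Consider the members that are $T^{-1/2}$-close to a given one. The point reached after $ik$ returns lies within $O(T^{-1/2})$ of a crossing of the given orbit with a slightly enlarged section. Once the crossing for $i-1$ is known, there are $O(k)$ choices for this crossing, and then at most $K_0$ choices for the next $k$ symbols. For large $\nu$ there are thus at most $(CkK_0)^{1+n/k}$ such members. Since $k$ is arbitrary, their number is $\nu^{o(1)}$.

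The potential induced on the subshift by the function $F$ of (2.4) has negative pressure. Hence (4.2) bounds the expected modulus of each group sum by $\nu^{o(1)}e^{-c_0n}$, with $c_0>0$ independent of $B$ and $\varepsilon$. There are at most $e^{Cl}$ groups. Choose $\varepsilon$ small and then $B$ large. As in the proof of Theorem 5.1, almost surely $\sup_{\mathcal R_\nu}\Xi_n'\le e^{-c_0n/4}$ for all large $\nu$.

For $B$ large and $\eta$ small, the right side of (6.3) is at most $e^{-cn}$. Iterate this bound, and apply (6.2) to the fewer than $2n$ remaining steps. This proves (6.1) for positive frequencies, and complex conjugation gives the negative ones. □
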